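\documentclass[11pt]{amsart}
\usepackage[a4paper,margin=27mm]{geometry}
\usepackage{amsmath,amssymb}
\newtheorem{thm}{Theorem}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}{Lemma}[section]
\newtheorem{prop}[lem]{Proposition}
\theoremstyle{remark}
\newtheorem{rem}[lem]{Remark}
\numberwithin{equation}{section}
\newcommand{\F}{\mathcal F}
\newcommand{\G}{\mathcal G}
\newcommand{\HH}{\mathcal H}
\newcommand{\OO}{\mathcal O}
\newcommand{\Sh}{\mathcal S}
\newcommand{\CC}{\mathbb C}
\newcommand{\KK}{\mathbb K}
\newcommand{\NN}{\mathbb N}
\newcommand{\PP}{\mathbb P}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\one}{\mathbf 1}
\newcommand{\Mov}{\overline{\mathrm{Mov}}{}^1}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Nm}{Nm}
\DeclareMathOperator{\Der}{Der}

\title{Algebraic integrability of $p$-closed foliations of arbitrary rank}
\author{Claude}
\date{Autonomous unpublished manuscript}

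\begin{document}

\begin{abstract}
The Ekedahl--Shepherd-Barron--Taylor conjecture predicts that a foliation which is $p$-closed for almost all primes is algebraically integrable. We prove it for every foliation whose minimal slope with respect to an ample class is non-negative. We also prove it, in every rank and dimension, for log canonical foliated pairs such that $-(K_\F+\Delta)$ is nef or $K_\F+\Delta$ has numerical dimension zero, and for foliations with a complete set of Liouvillian first integrals. This removes the restrictions on corank and dimension from theorems of Druel, Druel--Ou and Y.~Liu. The main tool is a Pl\"ucker inequality for Wronskians along the leaves, which takes the place of the Liouville hypothesis in Bost's algebraicity criterion.
\end{abstract}

\maketitle

\section{Introduction}

Let $\F$ be a foliation on a normal complex variety $X$. Choose a model of $(X,\F)$ over a finitely generated subring $R\subset\CC$. The foliation is \emph{$p$-closed for almost all primes} if, for all closed points $s$ of a dense open subset of $\Spec R$, the reduction $\F_s$ is stable under $p$-th powers of derivations, where $p=\operatorname{char}k(s)$. For complex foliations we shorten this to \emph{$p$-closed}.

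Algebraically integrable foliations are $p$-closed. Ekedahl, Shepherd-Barron and Taylor \cite{ESBT} conjectured the converse. Their conjecture contains the Grothendieck--Katz conjecture and is open even on surfaces.

\subsection*{Previous results}
Bost \cite{Bo} proved, over number fields, that a leaf of a $p$-closed foliation through an algebraic point is algebraic if it satisfies an analytic Liouville condition. This applies to invariant foliations on algebraic groups. Related criteria are due to the Chudnovskys \cite{CC} and Andr\'e \cite{An}. Lam and Litt \cite{LL} treat certain isomonodromy foliations.

More is known in corank one. Druel \cite{D2} and Druel--Ou \cite{DO} proved the conjecture for canonical corank one foliations with $K_\F\equiv0$ on projective klt varieties. Y.~Liu proved it for corank one foliations with a compact leaf on projective manifolds \cite{L1}. In \cite[Theorems A, B, C]{L2} he proved it for \emph{corank one} foliations in each of the following cases.
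\begin{itemize}
\item[(A)] $\F$ is transversely affine.
\item[(B)] $X$ is smooth and projective, $-K_\F$ is nef, and $\F$ either is canonical or has local holomorphic first integrals everywhere. In this case $\F$ is also regular and is a direct summand of $T_X$.
\item[(C)] $X$ is a normal projective \emph{threefold}, $(\F,\Delta)$ is log canonical, and $-(K_\F+\Delta)$ is nef.
\end{itemize}
The proofs of (B) and (C) reduce to the theorem of Druel and Ou. The proof of (C) also uses the foliated minimal model program in dimensions two and three.

\subsection*{New results}
All the results below hold in every rank and every dimension. Let $\Mov(X)\subset N^1(X)_{\mathbb R}$ be the closed cone generated by linear systems without fixed components. A curve class is \emph{movable} if it is non-negative on all effective divisors.

\begin{thm}\label{thm:main}
Let $\F$ be a $p$-closed foliation on a smooth complex projective variety $X$. If $\F$ is not algebraically integrable, then there is a nonzero class $M\in\Mov(X)$ such that
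\[
\mu^{\min}_\alpha(\F)\le -M\cdot\alpha\qquad\text{for every movable curve class }\alpha .
\]
\end{thm}

\begin{cor}\label{cor:slope}
Let $\F$ be a $p$-closed foliation on a normal projective variety of dimension $n$, and let $H$ be an ample divisor. If $\mu^{\min}_{H^{n-1}}(\F)\ge0$, then $\F$ is algebraically integrable.
\end{cor}

When $\mu^{\min}>0$, algebraicity holds without any arithmetic hypothesis, by Bogomolov--McQuillan \cite{BM}, Bost \cite{Bo} and Campana--P\u aun \cite{CP}. It can fail at slope zero, as linear foliations on abelian varieties show. Corollary~\ref{cor:slope} says that at slope zero the $p$-curvatures are the only obstruction.

\begin{thm}\label{thm:pairs}
Let $\F$ be a $p$-closed foliation on a normal projective variety $X$, and let $\Delta\ge0$ be a $\QQ$-divisor such that $K_\F+\Delta$ is $\QQ$-Cartier. Assume that $(\F,\Delta)$ is log canonical, or only that
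\begin{equation}\label{eq:lc}
a(E,\F,\Delta)\ge-1\quad\text{for every non-invariant prime divisor $E$ on or over $X$.}
\end{equation}
Then $\F$ is algebraically integrable in each of the following cases:
\begin{itemize}
\item[(i)] $-(K_\F+\Delta)$ is nef;
\item[(ii)] $K_\F+\Delta$ is pseudo-effective of numerical dimension zero.
\end{itemize}
\end{thm}

Theorem~\ref{thm:pairs} contains (C) and the theorem of Druel and Ou. It also contains the algebraicity statement in both cases of (B); see Remark~\ref{rem:local}. Its proof uses none of these results. It applies to all log canonical $\QQ$-Fano foliations, and to all log canonical foliations of rank $r$ and degree at most $r$ on $\PP^n$. The structural part of (B) extends as follows.

\begin{cor}\label{cor:regular}
Let $\F$ be a $p$-closed foliation with canonical singularities on a smooth projective variety $X$. If $-K_\F$ is nef, then $\F$ is algebraically integrable and regular, and $T_X=\F\oplus\mathcal E$ for a regular foliation $\mathcal E$.
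\end{cor}

Finally we extend (A). A meromorphic function on a connected analytic open subset of $X_{\rm reg}$ is \emph{Liouvillian} if it lies in the top field of a tower $\CC(X)=E_0\subset\dots\subset E_l$ of fields of meromorphic functions of the following kind. At each step $E_{j+1}=E_j(t)$, where either $t$ is algebraic over $E_j$, or one of $dt$ and $dt/t$ has coefficients in $E_j$.

\begin{thm}\label{thm:liouville}
Let $\F$ be a $p$-closed foliation on a normal complex variety. If $\F$ has Liouvillian first integrals $h_1,\dots,h_q$ with $dh_1\wedge\dots\wedge dh_q\ne0$, then it has $q$ algebraically independent rational first integrals. In particular, if $q$ is the corank of $\F$, then $\F$ is algebraically integrable.
\end{thm}

A transversely affine foliation is given by rational forms with $d\omega=\eta\wedge\omega$ and $d\eta=0$. It has the Liouvillian first integral $\int\exp(-\int\eta)\,\omega$. So (A) is the corank one case of Theorem~\ref{thm:liouville}.

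We do not prove the full conjecture, and the hypotheses of Theorem~\ref{thm:pairs} are natural limits. Allowing numerical dimension one would give the Grothendieck--Katz conjecture for flat bundles $V$ on a projective curve $C$. Indeed, the horizontal foliation on $\PP(V\oplus\OO_C)$ is regular, and its canonical class is the pull-back of $K_C$. Dropping \eqref{eq:lc} would give the conjecture for all foliations on $\PP^m$, since their linear pull-backs to $\PP^n$ are Fano for $n\gg0$.

\subsection*{Method and credits}
We study the osculating spaces, along the leaves, of a large space of polynomials. The Wronskians that occur generalize the extactic divisors of \cite{Pe}. Vanishing $p$-curvature makes them highly divisible, as in \cite{CC,An,Bo}, so they are large on average. An infinitesimal Pl\"ucker formula, as in the Weyl--Ahlfors theory of associated curves, then forces one of the osculating maps to have large degree. A slope estimate in the style of \cite{BM,CP} bounds that degree in terms of $-\mu^{\min}(\F)$. The Pl\"ucker step is the new ingredient. It averages over all leaves, so no information on the function theory of an individual leaf is needed.

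The reduction in Section~\ref{sec:pairs} follows \cite{D1} and \cite[\S5]{L2}. In Section~\ref{sec:liouville}, the use of the Cartier operator on a finite-dimensional space of closed forms is adapted from \cite[\S3]{L2}, and the Puiseux series argument comes from \cite{ACPW}.

\section{Conventions and quoted results}

A foliation is a saturated subsheaf $\F\subset T_X$ closed under the Lie bracket. We write $r$ for its rank and assume $r\ge1$ unless stated otherwise. Discrepancies are defined on birational models $\nu\colon Y\to X$ by
\[
K_{\nu^{-1}\F}=\nu^*(K_\F+\Delta)+\sum_E a(E,\F,\Delta)E .
\]
Log canonicity requires \eqref{eq:lc} and also $a(E,\F,\Delta)\geq0$ for invariant $E$.

A pseudo-effective $\QQ$-Cartier divisor $G$ has \emph{numerical dimension zero} if, for every ample Cartier divisor $A$, the numbers $h^0(mG+A)$ are bounded for sufficiently divisible $m>0$. This holds if $G\equiv0$.

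Put $\KK=\CC(X)$, and let $\KK_0\subset\KK$ be the field of rational first integrals of $\F$. Then $\operatorname{trdeg}(\KK/\KK_0)\ge r$, with equality exactly when $\F$ is algebraically integrable.

Choose $x_1,\dots,x_r\in\KK$ whose differentials form a basis of the generic fibre of $\F^*$, and let $\partial_1,\dots,\partial_r$ be the dual basis. A vector field tangent to $\F$ that kills all the $x_j$ is zero. Hence the $\partial_i$ commute. For the same reason, and because $p$-curvature is $p$-linear, a reduction $\F_s$ is stable under $p$-th powers if and only if all the $\partial_i^p$ vanish on it. We call $(\partial_i)$ a \emph{commuting frame}.

Being $p$-closed is unaffected by enlarging $R$ and by pull-back under dominant generically finite rational maps. If $\varphi$ is dominant and $\varphi^{-1}\G$ is $p$-closed, then so is $\G$. See \cite[\S2.3]{L2} for these elementary facts.

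We use the following results. The varieties in (Q1)--(Q4) are smooth and projective.

\begin{itemize}
\item[(Q1)] For a movable class $\alpha$, Harder--Narasimhan filtrations exist, and $\mu_\alpha^{\min}$ is additive under reflexive tensor products (\cite{GKP}, \cite[\S2]{CP}).
\item[(Q2)] A foliation with $\mu^{\min}_\alpha>0$ for some movable $\alpha$ is algebraically integrable \cite[Theorem 1.1]{CP}.
\item[(Q3)] Let $q\colon Y\to Z$ be surjective with connected general fibre $F$, and let $\HH=\ker dq$. Let $\Theta\ge0$ be a $\QQ$-divisor such that $(F,\Theta|_F)$ is log canonical and $\kappa(K_F+\Theta|_F)\ge0$. Then $K_\HH+\Theta$ is pseudo-effective \cite[Proposition 4.1]{D1}.
\item[(Q4)] Nakayama's negative part $N_\sigma(G)$ of a pseudo-effective class $G$ on $Y$ is an effective $\mathbb R$-divisor. It is subadditive in $G$, it vanishes on $\Mov(Y)$, and $G-N_\sigma(G)\in\Mov(Y)$ \cite[\S III.1]{Na}. If $G$ has numerical dimension zero, then $G\equiv N_\sigma(G)$ \cite[Theorem V.1.11]{Na}.
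\item[(Q5)] On smooth varieties over a perfect field of characteristic $p$, the Cartier operator $\mathcal C$ commutes with pull-back. For a closed one-form $\theta$ and a vector field $v$, it satisfies
$\bigl((\mathcal C\theta)(v)\bigr)^p=\theta(v^p)-v^{p-1}(\theta(v))$ \cite[\S4.4]{MP}.
\end{itemize}

\section{Proof of Theorem \ref{thm:main}}

Let $n=\dim X$, and assume that $\F$ is $p$-closed and not algebraically integrable. Fix the following data:
\begin{itemize}
\item a commuting frame $\partial_1,\dots,\partial_r$;
\item functions $y_1,\dots,y_{r+1}\in\KK$ that are algebraically independent over $\KK_0$, and an effective divisor $B$ bounding their poles;
\item a finite morphism $\pi\colon X\to\PP^n$.
\end{itemize}
Put $H=\pi^*\OO(1)$, and let $z=(z_1,\dots,z_n)$ be the pull-backs of the affine coordinates of $\PP^n$.

For an integer $D\ge1$, put $N=\binom{D+r+1}{r+1}$. Let $f\in\KK^N$ be the vector of all monomials of degree at most $D$ in $y_1,\dots,y_{r+1}$. We will let $D$ tend to infinity. The letters $c$ and $C$ denote positive constants that may change from line to line. They never depend on $D$ or on the indices $j,k,\gamma$ below.

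\subsection{Osculating sheaves}
Order $\NN^r$ first by the degree $|\gamma|=\sum\gamma_i$ and then lexicographically. This order is compatible with addition. Write $\one_i$ for the $i$-th unit vector, $\partial^\gamma=\prod\partial_i^{\gamma_i}$, and $\gamma!=\prod\gamma_i!$. Define
\[
\Gamma=\bigl\{\gamma\in\NN^r:\ \partial^\gamma f\notin\operatorname{span}_\KK(\partial^\delta f:\delta<\gamma)\bigr\}.
\]
The vectors $\partial^\gamma f$ with $\gamma\in\Gamma$ are linearly independent, and
\begin{equation}\label{eq:triangular}
\partial^\gamma f\in\operatorname{span}_\KK(\partial^\delta f:\delta\in\Gamma,\ \delta\le\gamma)\qquad\text{for all }\gamma\in\NN^r .
\end{equation}
Put
\[
\Gamma_j=\{\gamma\in\Gamma:|\gamma|\le j\},\qquad N_j=\#\Gamma_j,\qquad\sigma_j=\sum_{\gamma\in\Gamma_j}|\gamma| .
\]

\begin{lem}\label{lem:gamma}
\textup{(a)} If $\gamma\in\NN^r$ and $\gamma+\one_i\in\Gamma$, then $\gamma\in\Gamma$.

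\textup{(b)} $\#\Gamma=N$.

\textup{(c)} There are integers $k=k(D)$ such that $k/D\to\infty$ and $\sigma_k\ge c\,kN_k$.
\end{lem}

\begin{proof}
(a) If $\gamma\notin\Gamma$, apply $\partial_i$ to a relation expressing $\partial^\gamma f$ in terms of earlier derivatives. This shows that $\gamma+\one_i\notin\Gamma$.

(b) The span of all the $\partial^\gamma f$ is stable under the $\partial_i$. So is its annihilator in $\KK^N$ for the standard bilinear form. Suppose that the annihilator is nonzero. Choose in it a nonzero vector $a$ of minimal support, with one coordinate equal to $1$. Each $\partial_ia$ has smaller support and therefore vanishes. So $a\in\KK_0^N$ and $a\cdot f=0$. This contradicts the algebraic independence of the $y_l$ over $\KK_0$.

(c) Put $\epsilon=1/(2r+2)$, and choose $k\ge0$ maximizing $N_k/(k+1)^\epsilon$. By (a) and (b), every $\gamma\in\Gamma$ has $|\gamma|\le N-1$, so $N_{N-1}=N$. Hence
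\[
(k+1)^r\ge N_k\ge N^{1-\epsilon}\ge cD^{r+1/2},
\]
and $k/D\to\infty$. If $j+1\le(k+1)/2$, maximality gives $N_j\le2^{-\epsilon}N_k$. There are at least $k/2$ such integers $j\geq0$. Therefore
\[
\sigma_k=\sum_{j=0}^{k-1}(N_k-N_j)\ge\tfrac12(1-2^{-\epsilon})\,kN_k.\qedhere
\]
\end{proof}

Let $\Sh_j\subset\OO_X^N$ be the saturated subsheaf whose generic fibre is spanned by the $\partial^\gamma f$ with $|\gamma|\le j$. It has rank $N_j$. Set $\Sh_{-1}=0$, and put
\[
W_j=\bigwedge_{\gamma\in\Gamma_j}\partial^\gamma f,\qquad M_j=-c_1(\Sh_j),\qquad m_j=M_j\cdot H^{n-1}.
\]
The sheaf $\Sh_j$ is a subbundle outside a subset of codimension at least two. So $M_j$ is the class of the linear system without fixed components that defines the rational map
\[
\Phi_j=[W_j]\colon X\dashrightarrow\PP\bigl(\textstyle\bigwedge^{N_j}\CC^N\bigr).
\]
In particular $M_j\in\Mov(X)$.

\begin{lem}\label{lem:upper}
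For every movable class $\alpha$,
\[
M_j\cdot\alpha\le DN_j\,(B\cdot\alpha)-\sigma_j\,\mu^{\min}_\alpha(\F).
\]
\end{lem}

\begin{proof}
Let $\xi_1,\dots,\xi_l$ be local sections of $\F$, and let $h$ be a local section of $\OO_X(-DB)$. The vector $\xi_1\cdots\xi_l(hf)$ is regular and lies in $\Sh_l$. By the Leibniz rule, its class modulo $\Sh_{l-1}$ is $\OO_X$-linear in each argument. We obtain a generically surjective map
\[
\F^{\otimes l}\otimes\OO_X(-DB)\longrightarrow\Sh_l/\Sh_{l-1}
\]
to a torsion-free sheaf. By (Q1),
\[
c_1(\Sh_l/\Sh_{l-1})\cdot\alpha\ge(N_l-N_{l-1})\bigl(l\,\mu_\alpha^{\min}(\F)-D\,B\cdot\alpha\bigr).
\]
Sum over $0\le l\le j$.
\end{proof}

Most of the remaining work is to show that $m_j\ge c\,kN_k$ for some $j<k$.

\subsection{An arithmetic model}\label{sec:model}
Enlarge $R$ so that all the fixed data are defined over $k_0=\operatorname{Frac}R$, and let $X_0$ be the corresponding $k_0$-variety. Choose a transcendence basis $t=(t_1,\dots,t_d)$ of $k_0/\QQ$ in $R$, where $d=0$ is allowed. Let $e=[k_0(X_0):\QQ(t,z)]$.

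For a nonzero $g\in\ZZ[t,z]$, put $A_0=\ZZ[t,z,1/g]$, and let $A$ be the integral closure of $A_0$ in $k_0(X_0)$. We take $g$ so divisible that the following hold.
\begin{itemize}
\item $A$ is \'etale and free of rank $e$ over $A_0$.
\item $A$ contains $R$, the $x_i$ and the $y_l$, and it is stable under the $\partial_i$.
\item $\Spec A$ is an open subset of the given model. On it the $\partial_i$ form a basis of the foliation, and all its closed fibres over $R$ are stable under $p$-th powers.
\end{itemize}
Then
\begin{equation}\label{eq:pclosed}
\partial_i^{\,p}A\subset pA\qquad\text{for every prime $p$ and every $i$.}
\end{equation}
Indeed, a maximal ideal of $A$ containing $p$ lies over a maximal ideal $\mathfrak m$ of $R$, and $\partial_i^pA\subset\mathfrak mA$. Moreover, $A/pA$ is reduced and of finite type over $\mathbb F_p$, so the intersection of its maximal ideals is zero.

The set $\mathcal U$ of ring homomorphisms $A\to\CC$ is a complex manifold. It is an $e$-sheeted covering of $\{g\ne0\}\subset\CC^d\times\CC^n$. The $\partial_i$ are commuting holomorphic vector fields on $\mathcal U$, tangent to the slices on which $t$ is constant. A nonzero $a\in A$ has nonzero norm $\Nm(a)\in A_0$. So it vanishes on no nonempty open subset of $\mathcal U$, and $\log|a|$ is locally integrable.

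Fix a closed polydisc $P=P'\times P''\subset\CC^d\times\CC^n$ on which $g$ does not vanish. Its preimage $\Omega\subset\mathcal U$ consists of $e$ copies of $P$. Let $\lambda$ be Lebesgue measure on $\Omega$, normalized to have total mass one.

Let $W=\det(\partial^\gamma f)_{\gamma\in\Gamma}\in A\setminus\{0\}$. At a point of $\Omega$ where $W\neq0$, apply the Gram--Schmidt process to the ordered basis $(\partial^\gamma f)_{\gamma\in\Gamma}$ of the standard Hermitian space $\CC^N$. This gives an orthonormal basis $(u_\gamma)_{\gamma\in\Gamma}$ and numbers $\rho_\gamma=\langle\partial^\gamma f,u_\gamma\rangle>0$. We have
\[
\|W_j\|=\prod_{\gamma\in\Gamma_j}\rho_\gamma .
\]
Each $\rho_\gamma$ is the quotient of the norms of two nonzero vectors with entries in $A$. So we can define real numbers
\[
v(\gamma)=\int_\Omega\log\rho_\gamma\,d\lambda-\log\gamma!\qquad(\gamma\in\Gamma).
\]

\subsection{Three estimates}

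\begin{lem}[Cauchy estimate]\label{lem:cauchy}
For all $\gamma\in\Gamma$ we have $v(\gamma)\le C(|\gamma|+D)$.
\end{lem}

\begin{proof}
The joint flow of the $\partial_i$ starting in $\Omega$ exists for all complex times in a fixed small polydisc, and it stays in a fixed compact set. On that set $\|f\|\le C^D$. The vectors $\partial^\gamma f/\gamma!$ are the Taylor coefficients of $f$ along the flow. By Cauchy's inequalities, $\rho_\gamma\le\|\partial^\gamma f\|\le\gamma!\,C^{|\gamma|+D}$ on $\Omega$.
\end{proof}

\begin{lem}[Arithmetic estimate]\label{lem:arith}
For all $k\ge0$ we have
\[
\sum_{\gamma\in\Gamma_k}v(\gamma)\ge-C(k+D)N_k .
\]
\end{lem}

\begin{proof}
We first note that every nonzero $Q\in\ZZ[t,z]$ satisfies
\begin{equation}\label{eq:mean}
\operatorname{mean}_P\log|Q|\ge-C\deg Q .
\end{equation}
Indeed, the mean of $\log|T-a|$ over a fixed disc is bounded below independently of $a\in\CC$. So for a polynomial of degree $m$ in one variable with leading coefficient $a_m$, the mean of the logarithm of its modulus is at least $\log|a_m|-Cm$. Apply this to one variable after another. The last leading coefficient is a nonzero integer, which gives \eqref{eq:mean}.

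\emph{Divisibility.} Put
\[
b_\gamma=\prod_{p\,\nmid\, g}p^{\lfloor\gamma_1/p\rfloor+\dots+\lfloor\gamma_r/p\rfloor},\qquad b=\prod_{\gamma\in\Gamma_k}b_\gamma .
\]
The first product omits the finitely many primes that divide $g$ in $\ZZ[t,z]$. By \eqref{eq:pclosed}, we have $\partial^\gamma f\in b_\gamma A^N$. Legendre's formula and the convergence of $\sum_p\frac{\log p}{p(p-1)}$ give
\begin{equation}\label{eq:legendre}
\log b_\gamma\ge\log\gamma!-C|\gamma| .
\end{equation}
Let $h$ be a nonzero Pl\"ucker coordinate of $W_k$. Then $h\in bA$, so $\Nm(h)\in b^eA_0$.

\emph{Degree.} Fix generators of the $\ZZ$-algebra $A$ that include the $y_l$. Each $\partial_i$ raises the degree of an integer polynomial in these generators by at most a constant. So $h$ is such a polynomial of degree at most $\ell$, for an integer $\ell\le C(k+D)N_k$.

Fix an $A_0$-basis of $A$. Fix also $m$ such that, for each generator $a$, multiplication by $g^ma$ has a matrix with entries in $\ZZ[t,z]$. Then multiplication by $g^{m\ell}h$ has a matrix with entries in $\ZZ[t,z]$ of degree at most $C\ell$. Its determinant
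\[
Q=g^{em\ell}\Nm(h)
\]
is a nonzero integer polynomial of degree at most $C\ell$. Since $Q\in b^eA_0$ and $b$ is coprime to $g$, the integer $b^e$ divides $Q$ in $\ZZ[t,z]$.

\emph{Conclusion.} Apply \eqref{eq:mean} to $Q/b^e$, and use that $|g|$ is bounded on $P$. We get
\[
\int_\Omega\log\|W_k\|\,d\lambda\ge\int_\Omega\log|h|\,d\lambda=\frac1e\operatorname{mean}_P\log|\Nm h|\ge\log b-C\ell .
\]
The left side equals $\sum_{\Gamma_k}(v(\gamma)+\log\gamma!)$. Now use \eqref{eq:legendre}.
\end{proof}

For $\gamma\in\Gamma$ with $\gamma_i\ge1$, put
\[
\zeta_i(\gamma)=\int_\Omega\log\frac{\rho_\gamma}{\rho_{\gamma-\one_i}}\,d\lambda=\log\gamma_i+v(\gamma)-v(\gamma-\one_i).
\]

\begin{lem}[Pl\"ucker estimate]\label{lem:plucker}
For all $j\ge0$ and $1\le i\le r$,
\[
\sum_{\gamma\in\Gamma,\ |\gamma|=j+1,\ \gamma_i\ge1}\exp\bigl(2\zeta_i(\gamma)\bigr)\le C\,m_j .
\]
\end{lem}

\begin{proof}
\emph{A pointwise inequality.} Work at a point of $\Omega$ where $W\ne0$. Let
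\[
\psi=\partial_i\overline{\partial_i}\log\|W_j\|^2=\frac{\|(\partial_iW_j)^\perp\|^2}{\|W_j\|^2},
\]
where $\perp$ denotes the component orthogonal to $W_j$. On the span of the $\partial^\delta f$ with $\delta\in\Gamma_j$, define a linear map $T$ to $\CC^N$ by $T(\partial^\delta f)=\partial^{\delta+\one_i}f$. Then $\partial_iW_j$ is obtained by letting $T$ act as a derivation on $W_j=\|W_j\|\bigwedge_{\delta\in\Gamma_j}u_\delta$. Hence
\[
\psi=\sum_{\delta\in\Gamma_j}\ \sum_{\gamma\in\Gamma\setminus\Gamma_j}|\langle Tu_\delta,u_\gamma\rangle|^2 .
\]

Let $\gamma\in\Gamma$ have $|\gamma|=j+1$ and $\gamma_i\ge1$, and put $\delta=\gamma-\one_i\in\Gamma_j$. The vector $u_\delta$ equals $\rho_\delta^{-1}\partial^\delta f$ plus a combination of vectors $\partial^{\delta'}f$ with $\delta'\in\Gamma$ and $\delta'<\delta$. So $Tu_\delta$ equals $\rho_\delta^{-1}\partial^\gamma f$ plus a combination of vectors $\partial^{\delta'+\one_i}f$ with $\delta'+\one_i<\gamma$.

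By Cramer's rule, the coefficients in \eqref{eq:triangular} lie in $A[1/W]$, so those relations hold at our point. The vectors $\partial^{\delta'+\one_i}f$ are therefore orthogonal to $u_\gamma$. Thus $\langle Tu_\delta,u_\gamma\rangle=\rho_\gamma/\rho_\delta$, and
\begin{equation}\label{eq:pointwise}
\sum_{\gamma\in\Gamma,\ |\gamma|=j+1,\ \gamma_i\ge1}\Bigl(\frac{\rho_\gamma}{\rho_{\gamma-\one_i}}\Bigr)^2\le\psi .
\end{equation}

\emph{Integration.} Almost every $t^0\in P'$ has coordinates algebraically independent over $\QQ$. Fix such a point and one of the $e$ copies $\Sigma\subset\Omega$ of $\{t^0\}\times P''$. Each point of $\Sigma$ restricts to an embedding $\tau\colon R\to\CC$ with $\tau(t)=t^0$. There are finitely many such embeddings, so $\tau$ is constant on $\Sigma$. Thus $\Sigma$ is a polydisc, with coordinates $z$, in the conjugate variety $X^\tau=X_0\otimes_{k_0,\tau}\CC$.

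The maps $\pi$ and $\Phi_j$ are defined over $k_0$, so they induce maps on $X^\tau$ with the same intersection numbers. Let $\omega_{FS}$ denote the Fubini--Study form in the class $c_1(\OO(1))$. Resolving the indeterminacy of $\Phi_j$ and using the projection formula gives
\[
\int_{X^\tau}\Phi_j^*\omega_{FS}\wedge(\pi^*\omega_{FS})^{n-1}=m_j .
\]
Here the integral is over the domain of definition of $\Phi_j$, and the integrand is non-negative.

On $\Sigma\cap\{W\neq0\}$, the semipositive form $\Phi_j^*\omega_{FS}$ equals $\frac{\sqrt{-1}}{2\pi}\partial\bar\partial\log\|W_j\|^2$. In the coordinates $z\in P''$, the form $\pi^*\omega_{FS}$ is a fixed K\"ahler form, independent of $t^0$. The coefficients of $\partial_i=\sum_l(\partial_iz_l)\,\partial/\partial z_l$ are bounded on $\Omega$. A semipositive Hermitian form is bounded by its trace, so
\[
\psi\,d\mathrm{vol}(z)\le C\,\Phi_j^*\omega_{FS}\wedge(\pi^*\omega_{FS})^{n-1}\qquad\text{on }\Sigma\cap\{W\neq0\},
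\]
with $C$ independent of $\Sigma$. By Fubini's theorem, $\int_\Omega\psi\,d\lambda\le Cm_j$. Now integrate \eqref{eq:pointwise} and apply Jensen's inequality to each term.
\end{proof}

\subsection{End of the proof}
Take $k=k(D)$ from Lemma~\ref{lem:gamma}(c), with $D$ so large that $k\ge D$. Choose $i$ such that
\[
s:=\sum_{\gamma\in\Gamma_k}\gamma_i\ \ge\ \sigma_k/r\ \ge\ c\,kN_k .
\]
Let $\Gamma'=\{\gamma\in\Gamma_k:\gamma_i\ge1\}$. For $\gamma\in\Gamma'$, put
\[
w(\gamma)=\#\{l\ge0:\gamma+l\one_i\in\Gamma_k\}\le k .
\]
By Lemma~\ref{lem:gamma}(a) and telescoping, every function $\phi$ on $\Gamma_k$ satisfies
\[
\sum_{\gamma\in\Gamma'}w(\gamma)\bigl(\phi(\gamma)-\phi(\gamma-\one_i)\bigr)=\sum_{\gamma\in\Gamma_k}\bigl(\phi(\gamma)-\phi(\gamma-\gamma_i\one_i)\bigr).
\]
Taking $\phi(\gamma)=\gamma_i$ gives $\sum_{\Gamma'}w=s$. Taking $\phi(\gamma)=\log\gamma_i!+v(\gamma)$ gives
\begin{align*}
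\sum_{\Gamma'}w\,\zeta_i&=\sum_{\Gamma_k}\log\gamma_i!+\sum_{\Gamma_k}v(\gamma)-\sum_{\Gamma_k}v(\gamma-\gamma_i\one_i)\\
&\ge s\log(s/N_k)-s-CkN_k\ \ge\ s(\log k-C).
\end{align*}
For the first sum we used $\log m!\ge m\log m-m$ and the convexity of $x\log x$. For the second we used Lemma~\ref{lem:arith}, and for the third Lemma~\ref{lem:cauchy}.

Apply Jensen's inequality with the weights $w/s$, and then Lemma~\ref{lem:plucker}. This gives
\[
c\,k^2\le\frac1s\sum_{\Gamma'}w\exp(2\zeta_i)\le\frac ks\sum_{\Gamma'}\exp(2\zeta_i)\le\frac{Ck}{s}\sum_{j=0}^{k-1}m_j .
\]
Hence there is $j=j(D)<k$ with $m_j\ge c\,kN_k$.

Put $M^{(D)}=M_j/(kN_k)\in\Mov(X)$ and $\theta_D=\sigma_j/(kN_k)\in[0,1]$. Then $M^{(D)}\cdot H^{n-1}\ge c$. By Lemma~\ref{lem:upper},
\[
M^{(D)}\cdot\alpha\le\frac Dk\,B\cdot\alpha-\theta_D\,\mu^{\min}_\alpha(\F)\qquad\text{for all movable }\alpha .
\]
Taking $\alpha=H^{n-1}$ shows that the pseudo-effective classes $M^{(D)}$ have bounded degree, so they form a bounded set. Along a subsequence, $M^{(D)}\to M^\infty\ne0$ and $\theta_D\to\theta$. Since $D/k\to0$, we obtain
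\[
M^\infty\cdot\alpha\le-\theta\,\mu^{\min}_\alpha(\F)\qquad\text{for all movable }\alpha .
\]
Taking $\alpha=H^{n-1}$ again shows that $\theta>0$. The class $M=M^\infty/\theta$ proves Theorem~\ref{thm:main}.\qed

\section{Slopes and foliated pairs}\label{sec:pairs}

\begin{proof}[Proof of Corollary~\ref{cor:slope}]
Suppose that $\F$ is not algebraically integrable. Let $\nu\colon Y\to X$ be a resolution, and put $L=\nu^*H$. Exceptional divisors have degree zero on $L^{n-1}$, so $\mu^{\min}_{L^{n-1}}(\nu^{-1}\F)=\mu^{\min}_{H^{n-1}}(\F)\ge0$. Theorem~\ref{thm:main} gives a nonzero $M\in\Mov(Y)$ with $M\cdot L^{n-1}\le0$.

Write $L\sim_\QQ A+E$ with $A$ ample and $E$ effective. A general member of a linear system without fixed components meets $E$ properly. So $M\cdot E\cdot L^a\cdot A^{n-2-a}\ge0$ for $0\le a\le n-2$. Replacing one factor $L$ by $A$ at a time, we get $M\cdot L^{n-1}\ge M\cdot A^{n-1}>0$. This is a contradiction.
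\end{proof}

Write $G_1\succeq G_2$ if $G_1-G_2$ is pseudo-effective. A foliation is \emph{purely transcendental} if no positive-dimensional subvariety through a very general point is tangent to it.

\begin{prop}\label{prop:transc}
Let $\G\ne0$ be a purely transcendental $p$-closed foliation on a smooth projective variety $Z$. Then $K_\G\succeq M$ for some nonzero $M\in\Mov(Z)$.
\end{prop}

\begin{proof}
Let $\alpha$ be movable. Suppose that the maximal destabilizing subsheaf $\G_1\subset\G$ has positive slope. By (Q1), the bracket $\bigwedge^2\G_1\to\G/\G_1$ vanishes, so $\G_1$ is a foliation. By (Q2) it has algebraic leaves, which contradicts pure transcendence.

Hence all Harder--Narasimhan slopes of $\G$ are non-positive. With $M$ as in Theorem~\ref{thm:main}, we get
$-K_\G\cdot\alpha\le\mu^{\min}_\alpha(\G)\le-M\cdot\alpha$.
This holds for every movable $\alpha$, so $K_\G\succeq M$.
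\end{proof}

\begin{lem}\label{lem:movable}
Let $q\colon Y\to Z$ be a surjective morphism of smooth projective varieties, and let $0\ne M\in\Mov(Z)$. If a $\QQ$-divisor $G$ on $Y$ satisfies $G\succeq q^*M$, then $G$ does not have numerical dimension zero.
\end{lem}

\begin{proof}
Write $M=\lim c_lL_l$, where $c_l>0$ and $|L_l|$ has no fixed components. Write $q^*L_l=L_l'+E_l$, where $E_l$ is the fixed part of the pulled-back system. Then $q(E_l)$ has codimension at least two. Let $A$ be ample on $Y$, and let $F$ be a general fibre of $q$, of dimension $m$. We have
\[
q_*(L_l'\cdot A^m)=(A^m\cdot F)\,L_l .
\]
The classes $c_lL_l'$ are bounded, because $c_lq^*L_l\succeq c_lL_l'\succeq0$. A limit point $M'\in\Mov(Y)$ satisfies $q^*M\succeq M'$, and it is nonzero by the displayed formula.

Thus $G\equiv M'+G_1$ with $G_1$ pseudo-effective. By (Q4), $N_\sigma(G)\le N_\sigma(G_1)$. Hence
\[
G-N_\sigma(G)\succeq M'+G_1-N_\sigma(G_1)\succeq M' .
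\]
So $G\not\equiv N_\sigma(G)$, and (Q4) gives the claim.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:pairs}]
Put $P=-(K_\F+\Delta)$ in case (i), and $P=0$ in case (ii). In both cases $P$ is nef, and $G=K_\F+\Delta+P$ is pseudo-effective of numerical dimension zero.

Suppose that $\F$ is not algebraically integrable. Taking the quotient by the algebraic part of $\F$ \cite[Definition 2.3]{D1}, we write $\F=\varphi^{-1}\G$. Here $\varphi\colon X\dashrightarrow Z$ is dominant with irreducible general fibres, and $\G\ne0$ is purely transcendental. The foliation $\G$ is $p$-closed.

By flattening and resolution, we may take $Z$ smooth and projective and find a log resolution $\nu\colon Y\to X$ of $(X,\Delta)$ with two properties. First, $q=\varphi\circ\nu$ is a morphism. Second, every prime divisor whose image in $Z$ has codimension at least two is $\nu$-exceptional. Put $\F_Y=\nu^{-1}\F$ and $\HH=\ker dq\subset\F_Y$. If $q$ is birational, then $\HH=0$ and we set $K_\HH=0$.

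Over the open set where $\G$ is a subbundle, $dq$ induces a map $\F_Y/\HH\to q^*\G$. It is an isomorphism near a general fibre $F$. Taking determinants, we get
\begin{equation}\label{eq:canonical}
K_{\F_Y}\sim K_\HH+q^*K_\G+E_1-E_2,\qquad K_{\F_Y}|_F\sim K_F,
\end{equation}
where $E_1,E_2\ge0$ and $E_2$ is $\nu$-exceptional.

Write
\[
K_{\F_Y}+\Delta^+-\Delta^-=\nu^*(K_\F+\Delta),
\]
with $\Delta^+$ and $\Delta^-$ effective and without common components. The divisor $\Delta^-$ is $\nu$-exceptional. Let $\Theta$ be the part of $\Delta^+$ whose components dominate $Z$. A divisor dominating $Z$ is not $\HH$-invariant, so it is not $\F_Y$-invariant. By \eqref{eq:lc}, the coefficients of $\Theta$ are at most one.

We claim that $K_\HH+\Theta+\nu^*P$ is pseudo-effective. This is clear if $\HH=0$. Otherwise, let $A$ be ample on $Y$, and let $\epsilon>0$ be rational. By Bertini's theorem, there is an effective $\Theta_\epsilon\sim_\QQ\nu^*P+\epsilon A$ such that $\Theta+\Theta_\epsilon$ has simple normal crossing support and coefficients at most one. On a general fibre, $(F,(\Theta+\Theta_\epsilon)|_F)$ is log canonical, and
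\[
K_F+(\Theta+\Theta_\epsilon)|_F\sim_\QQ(\nu^*G+\Delta^-+\epsilon A)|_F .
\]
The divisor $\nu^*G+\Delta^-+\epsilon A$ is big, so its restriction to a general $F$ has non-negative Iitaka dimension. By (Q3), $K_\HH+\Theta+\Theta_\epsilon$ is pseudo-effective. Letting $\epsilon\to0$ proves the claim.

Put $G'=\nu^*G+\Delta^-+E_2$. By \eqref{eq:canonical},
\[
G'\equiv(K_\HH+\Theta+\nu^*P)+(\Delta^+-\Theta)+E_1+q^*K_\G\ \succeq\ q^*K_\G .
\]
By Proposition~\ref{prop:transc} and Lemma~\ref{lem:movable}, $G'$ does not have numerical dimension zero.

On the other hand, let $A$ be any ample Cartier divisor on $Y$. Choose an ample Cartier divisor $A_X$ on $X$ with $|\nu^*A_X-A|\ne\emptyset$. The divisor $\Delta^-+E_2$ is effective and exceptional, and $X$ is normal. So for sufficiently divisible $m$,
\[
h^0(Y,mG'+A)\le h^0(Y,mG'+\nu^*A_X)=h^0(X,mG+A_X).
\]
The right side is bounded. This is a contradiction.
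\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:regular}]
By Theorem~\ref{thm:pairs}, $\F$ is algebraically integrable. We conclude as in \cite{L2}. The algebraic part of a canonical foliation on a $\QQ$-factorial klt projective variety is induced by an almost holomorphic map \cite[Theorem 5.4]{CS}. So $\F$ has a compact leaf. A foliation on a projective manifold with nef anti-canonical class and a compact leaf is regular and has a complementary regular foliation \cite[Theorem 1.1 and Corollary 1.2]{Ou}.
\end{proof}

\begin{rem}\label{rem:local}
Let $X$ be smooth, and let $\F$ have corank one and local holomorphic first integrals everywhere. Then \eqref{eq:lc} holds with $\Delta=0$. Indeed, suppose that the centre of $E$ lies in the singular locus of $\F$. The differential of a local first integral vanishes along this centre. So the pull-back of the first integral is constant on an open piece of $E$, and $E$ is invariant. For every other $E$ we have $a(E,\F)\ge0$, because regular foliations are canonical \cite[Lemma 3.10]{AD}.
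\end{rem}

\section{Liouvillian first integrals}\label{sec:liouville}

In the next two propositions, $\omega$ is only assumed to vanish on $\F$. The corank one foliation defined by $\omega$ need not be $p$-closed.

\begin{prop}\label{prop:closed}
Let $\F$ be $p$-closed. If a nonzero closed rational one-form $\omega$ vanishes on $\F$, then $\F$ has a nonconstant rational first integral.
\end{prop}

\begin{proof}
Let $U\subset X$ be a dense smooth affine open set on which $\omega$ is regular and a commuting frame is a basis of $\F$.

There is a morphism $a\colon U\to G$ to a connected commutative algebraic group such that $\omega=a^*\beta_0$ for an invariant form $\beta_0$. This is classical \cite{FW}, and we recall the construction. The quasi-Albanese map $U\to G_0$ induces an isomorphism on $H^1_{dR}$. Let $G_1\to G_0$ be the universal vector extension. Its invariant forms represent all of $H^1_{dR}(G_1)=H^1_{dR}(G_0)$. Since $U$ is affine, the map lifts to $a_1\colon U\to G_1$. Thus $\omega=a_1^*\beta_1+dh$, with $\beta_1$ invariant and $h\in\OO(U)$. Take $G=G_1\times\mathbb G_a$ and $a=(a_1,h)$.

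Let $\mathfrak g=\operatorname{Lie}G$. Let $V\subset\mathfrak g^*$ be the kernel of the linear map
\[
\mathfrak g^*\to\OO(U)^r,\qquad\beta\mapsto\bigl((a^*\beta)(\partial_i)\bigr)_i ,
\]
and put $\mathfrak h=V^\perp\subset\mathfrak g$. Note that $\beta_0\in V$. Spread out all these data. Finitely many linearly independent elements of $\OO(U)^r$ remain independent on the fibres over a dense open subset of the base. So we may assume that $V_s$ is the kernel of the reduced map at every closed point $s$.

Invariant forms on $G_s$ are closed. The Cartier operator preserves them, since it commutes with translations. Let $\beta\in V_s$. Applying (Q5) to $a^*\beta$ and $\partial_i$ gives $(a^*\mathcal C\beta)(\partial_i)=0$, so $\mathcal C\beta\in V_s$. Applying (Q5) to $\beta$ and an invariant vector field $v\in\mathfrak h_s$ then gives $\beta(v^p)=0$. Hence the invariant foliation on $G$ defined by $\mathfrak h$ is $p$-closed.

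We claim that $\mathfrak h$ is the Lie algebra of an algebraic subgroup $G'$. Over number fields this is \cite[Theorem 2.3]{Bo}. In general, assume $\mathfrak h\neq0$, and take a normal equivariant projective compactification of $G$. There the foliation defined by $\mathfrak h$ is generically generated by global sections, so its minimal slope is non-negative. By Corollary~\ref{cor:slope}, its general leaf is algebraic. The leaves in $G$ are the cosets of $\exp\mathfrak h$, so the Zariski closure $G'$ of $\exp\mathfrak h$ has dimension $\dim\mathfrak h$. This proves the claim.

The differential of the composite $U\to G/G'$ kills $\F$. This morphism is nonconstant, because $\omega\ne0$ is the pull-back of an invariant form on $G/G'$. It therefore yields a nonconstant rational first integral.
\end{proof}

\begin{prop}\label{prop:affine}
Let $\F$ be $p$-closed. Suppose that there are rational one-forms $\omega$ and $\eta$ with
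\begin{equation}\label{eq:affine}
\omega\ne0,\qquad\omega|_\F=0,\qquad d\omega=\eta\wedge\omega,\qquad d\eta=0 .
\end{equation}
Then $\F$ has a nonconstant rational first integral.
\end{prop}

\begin{proof}
Suppose that $\KK_0=\CC$. On $X\times\mathbb G_m$, with coordinate $w$ on the second factor, put
\[
\tilde\partial_i=\partial_i-\eta(\partial_i)\,w\,\partial_w .
\]
These vector fields commute because $d\eta=0$, so they span a foliation $\tilde\F$. By \eqref{eq:affine}, the Lie derivative $\mathcal L_{\partial_i}\omega$ equals $\eta(\partial_i)\omega$. Hence $\mathcal L_{\tilde\partial_i}(w\omega)=0$.

On almost all reductions we have $\partial_i^p=0$, so $\tilde\partial_i^{\,p}=b_i\,\partial_w$ for some function $b_i$. In characteristic $p$, every vector field $v$ satisfies $\mathcal L_{v^p}=(\mathcal L_v)^p$. Therefore $b_i\omega=\mathcal L_{b_i\partial_w}(w\omega)=0$, and $b_i=0$. Thus $\tilde\F$ is $p$-closed.

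The nonzero closed form $dw/w+\eta$ vanishes on $\tilde\F$. By Proposition~\ref{prop:closed}, $\tilde\F$ has a nonconstant first integral $h\in\KK(w)$. Expand $h=\sum h_mw^m$ in $\KK((w))$. Each term is again a first integral. Since $h_0\in\KK_0=\CC$, we have $h_m\ne0$ for some $m\ne0$. The closed form $dh_m/h_m-m\eta$ then vanishes on $\F$. By Proposition~\ref{prop:closed}, it is zero.

Adjoin an element $u$ with $u^m=h_m$. Then $\eta=du/u$, so $\omega/u$ is closed. By Proposition~\ref{prop:closed} once more, there is a nonconstant first integral in $\KK(u)$. The coefficients of its monic minimal polynomial over $\KK$ are first integrals, and they are not all constant. This contradicts $\KK_0=\CC$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:liouville}]
It suffices to show that every Liouvillian first integral $h$ is killed by $\Der(\KK/\KK_0)$. Indeed, $dh_1,\dots,dh_q$ then lie in the span of the differentials of elements of $\KK_0$, so $\operatorname{trdeg}(\KK_0/\CC)\ge q$.

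Let $\KK=E_0\subset\dots\subset E_l\ni h$ be a Liouvillian tower. The derivations in $\Der(\KK/\KK_0)$ act on each $E_j$ and on its algebraic closure $\overline{E_j}$. From now on, all forms and exterior derivatives are relative to $\KK_0$. Thus a form over $E$ is an element of $\Omega^\bullet_{\KK/\KK_0}\otimes_\KK E$. Such a form can be restricted to $\F$, since the generic fibre of $\F$ lies in $\Der(\KK/\KK_0)$.

Suppose that $dh\ne0$. Then $(\omega,\eta)=(dh,0)$ solves \eqref{eq:affine} over $\overline{E_l}$.

\emph{Descent.} We show that a solution over $\overline{E_{j+1}}$ gives one over $\overline{E_j}$, following the extension of Singer's theorem \cite{Si} in \cite{ACPW}. We may assume that $E_{j+1}=E_j(t)$ with $t$ transcendental. Then $dt=t^\varepsilon\theta$, where $\varepsilon\in\{0,1\}$ and $\theta$ is a closed form over $E_j$.

Embed $\overline{E_{j+1}}$ in the field of Puiseux series in $t^{-1}$ over $\overline{E_j}$. Derivations extend uniquely to algebraic extensions, so $d$ acts term by term:
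\[
d(t^a\beta)=t^a\,d\beta+a\,t^{a-1+\varepsilon}\,\theta\wedge\beta .
\]
In particular, $d$ does not raise the degree in $t$. Write $\omega=\sum t^a\omega_a$ and $\eta=\sum t^a\eta_a$. Replacing $(\omega,\eta)$ by $(t^{-b}\omega,\ \eta-b\,dt/t)$ with $b=\deg\omega$, we may assume that $\omega$ has degree zero. Then $\omega_0\ne0$ and $\omega_0|_\F=0$.

If $\deg\eta\le0$, the terms of degree zero show that $(\omega_0,\eta_0)$ solves \eqref{eq:affine}. If $a=\deg\eta>0$, the terms of degree $a$ give
\[
\eta_a\wedge\omega_0=0,\qquad d\eta_a=-\varepsilon a\,\theta\wedge\eta_a .
\]
So $\eta_a$ is a nonzero multiple of $\omega_0$, and $(\eta_a,-\varepsilon a\theta)$ solves \eqref{eq:affine}. By descending induction on $j$, there is a solution over $\overline\KK$.

\emph{Conclusion.} Let $k\subset\overline\KK$ be the algebraic closure of $\KK_0$. The solution is defined over a finite extension $\KK'$ of $\KK k$. The field $\KK'$ is the function field of a $k$-variety, on which the $\partial_i$ define a foliation $\F'$.

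The foliation $\F'$ is $p$-closed. To see this, take a ring $A$ as in \S\ref{sec:model} for a smooth projective model of $X$; the proof of \eqref{eq:pclosed} uses only that $\F$ is $p$-closed. The relation \eqref{eq:pclosed} persists when we adjoin finitely many elements of $k$ to $A$, because the $\partial_i$ kill them. After adjoining enough such elements, we obtain a model of a $k$-variety with function field $\KK k$. Finally, $p$-closedness passes to the finite extension $\KK'$.

The field $k$ is algebraically closed of characteristic zero and has the cardinality of $\CC$, so it is isomorphic to $\CC$. Proposition~\ref{prop:affine} therefore gives a first integral of $\F'$ in $\KK'\setminus k$. But the monic minimal polynomial over $\KK$ of any first integral in $\overline\KK$ has coefficients in $\KK_0$, so such a first integral lies in $k$. This contradiction completes the proof.
\end{proof}

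\end{document}
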